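\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ff}[1]{l^{\underline{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{mpropo}[theorem]{Main Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}
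\begin{document}

\title[The Riesz transform and the Jones--Wolff energy]{The Riesz transform and the Jones--Wolff energy in dimension or codimension at most eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a finite measure in $\R^d$ whose maximal $n$-dimensional density is in $L^2(\mu)$, and let $\RR^n\mu$ be its $n$-dimensional Riesz transform. We prove that
$$\int\!\!\int_0^\infty \beta_{2,\mu}^n(x,r)^2\,\frac{\mu(B(x,r))}{r^n}\,\frac{dr}r\,d\mu(x)\leq C\,\|\RR^n\mu\|_{L^2(\mu)}^2$$
if $n\leq 11$ or $d-n\leq10$, and so for every $n$ if $d\leq22$. Codimension $11$ is covered with an additional density term. D\k{a}browski and Tolsa obtained this estimate for $d=n+1$, under a growth condition and with an additive error. For non-integer $s$ with $\min(s,d-s)<11$ we show that $\|\RR^s\mu\|_{L^2(\mu)}^2$ is comparable to the Wolff energy, which proves the Mateu--Prat--Verdera conjecture in this range. The main tool is an identity that writes $\|\RR^s\mu\|_{L^2(\mu)}^2$ as a sum of square functions.
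\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<s<d$ and put $K_s(x)=x/|x|^{s+1}$ for $x\in\R^d\setminus\{0\}$. The truncated $s$-dimensional Riesz transforms of a finite Radon measure $\mu$ are the vector fields
$$\RR^s_\ve\mu(x)=\int_{|x-y|>\ve}K_s(x-y)\,d\mu(y),\qquad \ve>0.$$
We write $\RR^s\mu\in L^2(\mu)$ if there is a vector field in $L^2(\mu)$, which is then unique and is denoted by $\RR^s\mu$, such that
\begin{equation}\label{eqweak}
\int\vphi\,\RR^s\mu\,d\mu=\lim_{\ve\to0}\int\vphi\,\RR^s_\ve\mu\,d\mu\quad\mbox{ for all bounded Lipschitz functions $\vphi$.}
\end{equation}
This agrees with the principal value if the latter exists $\mu$-a.e.\ and $\sup_\ve|\RR^s_\ve\mu|\in L^1(\mu)$. For a Radon measure $\mu$, finite or not, the operator $\RR^s_\mu$ is called bounded in $L^2(\mu)$ if the maps $f\mapsto\RR^s_\ve(f\mu)$ are bounded in $L^2(\mu)$ with norms independent of $\ve$.

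The subject of this paper is the geometric information contained in $\|\RR^s\mu\|_{L^2(\mu)}$. It is expressed through the densities
$$\theta^s_\mu(x,r)=\frac{\mu(B(x,r))}{r^s},\qquad M_s\mu(x)=\sup_{r>0}\theta^s_\mu(x,r),$$
and, when $s=n$ is an integer, through the coefficients
$$\beta^n_{2,\mu}(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
where $L$ runs over the affine $n$-planes of $\R^d$. The Jones--Wolff energy and the Wolff energy are, respectively,
\begin{align*}
\WW_n(\mu)&=\int\!\!\int_0^\infty\beta^n_{2,\mu}(x,r)^2\,\theta^n_\mu(x,r)\,\frac{dr}r\,d\mu(x)&&\mbox{for integer $n$,}\\
\WW_s(\mu)&=\int\!\!\int_0^\infty\theta^s_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)&&\mbox{for non-integer $s$.}
\end{align*}

D\k{a}browski and Tolsa \cite[Theorem 1.1]{DT} proved that if $d=n+1$, $M_n\mu\leq\theta_0$ on the support of $\mu$, and $\sup_\ve|\RR^n_\ve\mu|\in L^1(\mu)$, then
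\begin{equation}\label{eqDT}
\WW_n(\mu)\leq C\,\big(\|\RR^n\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\big).
\end{equation}
The case $n=1$ is due to Azzam and Tolsa \cite{AT}. Later Tolsa \cite{To} found a local version of \eqref{eqDT}, again in codimension $1$. There the growth condition is relaxed to the square integrability of $M_n\mu$, and the error term involves the upper density of $\mu$. For AD-regular measures, \eqref{eqDT} contains the solution of the David--Semmes problem in codimension $1$ \cite{NToV}. That problem has recently been solved in all codimensions in \cite{OA}, where AD-regularity is assumed throughout.

Our first result extends \eqref{eqDT} to higher codimensions and removes the error term.

\begin{theorem}\label{teo1}
Let $1\leq n<d$ be integers with $n\leq11$ or $d-n\leq10$. Let $\mu$ be a finite Radon measure in $\R^d$ such that $M_n\mu\in L^2(\mu)$ and $\RR^n\mu\in L^2(\mu)$. Then
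\begin{equation}\label{eqteo1}
\int\!\!\int_0^\infty\beta^n_{2,\mu}(x,r)^2\,\theta^n_\mu(x,r)\,\frac{dr}r\,d\mu(x)\leq C\,\|\RR^n\mu\|_{L^2(\mu)}^2,
\end{equation}
where $C$ depends only on $d$. If $d-n=11$, the same holds after adding $C\|M_n\mu\|_{L^2(\mu)}^2$ to the right hand side.
\end{theorem}

Thus \eqref{eqteo1} holds for all $n$ when $d\leq22$, and \eqref{eqDT} holds for all $n$ when $d\leq23$. Under the growth condition, the inequality converse to \eqref{eqDT} is known in every dimension, by Girela-Sarri\'on \cite{Gi}.

The same argument applies to non-integer exponents.

\begin{theorem}\label{teo2}
Let $0<s<d$ be a non-integer with $\min(s,d-s)<11$. Let $\mu$ be a finite Radon measure in $\R^d$ such that $M_s\mu\in L^2(\mu)$ and $\RR^s\mu\in L^2(\mu)$. Then
$$\int\!\!\int_0^\infty\theta^s_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\approx\|\RR^s\mu\|_{L^2(\mu)}^2,$$
with constants depending only on $d$ and $s$.
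\end{theorem}

The bound $\sup_\ve\|\RR^s_\ve\mu\|_{L^2(\mu)}^2\lesssim\WW_s(\mu)$ was shown in \cite{ENV} without restrictions on $s$ and $d$, so the new part is the opposite estimate. The condition on $M_s\mu$ is only qualitative, but it cannot be omitted here. Indeed, a smooth compactly supported density on a $k$-plane, with $1\leq k<s<k+1$, has bounded Riesz transform and infinite Wolff energy.

The two theorems lead to a description of the measures with bounded Riesz transform.

\begin{coro}\label{coro1}
Let $0<s<d$ with $\min(s,d-s)\leq11$. For a Radon measure $\mu$ in $\R^d$ without atoms, the following are equivalent:
\begin{itemize}
\item[(a)] $\RR^s_\mu$ is bounded in $L^2(\mu)$;
\item[(b)] there is $C$ such that $M_s\mu\leq C$ in $\R^d$ and $\WW_s(\mu|_Q)\leq C\mu(Q)$ for every cube $Q$;
\item[(c)] every singular integral operator with a smooth odd kernel $K$ such that $|\nabla^jK(x)|\leq C_j|x|^{-s-j}$ for all $j\geq0$ is bounded in $L^2(\mu)$.
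\end{itemize}
\end{coro}

For non-integer $s$, the implication (a)$\Rightarrow$(b) is the conjecture of Mateu, Prat, and Verdera. It was proved for $0<s<1$ in \cite{MPV} and for $d-1<s<d$ in \cite{JNRT}. The conjecture is often phrased in terms of the capacity $\gamma_s(E)=\sup|\langle U,1\rangle|$, where $U$ runs over the distributions supported on the compact set $E$ with $\|K_s*U\|_\infty\leq1$, and of the Riesz capacities $\dot C_{\alpha,p}$ of nonlinear potential theory \cite{AH}.

\begin{coro}\label{coro2}
Let $0<s<d$ be a non-integer with $\min(s,d-s)<11$. Then
$$\gamma_s(E)\approx\dot C_{\frac23(d-s),\frac32}(E)\quad\mbox{ for every compact set $E\subset\R^d$.}$$
In particular, this holds for all non-integer $s$ when $d\leq22$.
\end{coro}

One would like to have these results for all $0<s<d$. We have not been able to prove or disprove them when $11<s<d-11$. The first integer case left open is $n=12$, $d=24$. The number $11$ comes from one explicit polynomial, and we do not claim that it has any geometric meaning.

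\subsection{Sketch of the proof}
The quantity $\|\RR^s\mu\|_{L^2(\mu)}^2$ is the integral of $K_s(x-y)\cdot K_s(x-z)$ against $\mu\times\mu\times\mu$, so it depends only on the symmetrization of this kernel in $x,y,z$. For $s\leq1$ the symmetrization is non-negative. This is the curvature method of Melnikov and Verdera \cite{Me}, \cite{MV}, used for $s<1$ in \cite{MPV}. For $s>1$ it changes sign; see Farag \cite{Fa}.

We look instead for a second kernel which has the same symmetrization and is positive definite in $(y,z)$ for each fixed $x$. This way of certifying the positivity of a triple integral is borrowed from the three-point bounds of discrete geometry \cite{BV}, \cite{CW}; see also \cite{BFG}. Positive definiteness is read off from a Mellin transform, as in the study of weighted positivity for powers of the Laplacian \cite{Ei}. In Section~\ref{secsym} we construct such a kernel for $s=11$. It is a rational function of the squared sides of the triangle $xyz$, and it does not depend on $d$.

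In Section~\ref{secfirst} we pass to smaller exponents, with the help of M.~Riesz's fractional integral on the light cone \cite{Ri}. Applying the same identity to triangles of frequencies exchanges $s$ and $d-s$. The outcome is the First Main Proposition: for absolutely continuous measures, the Riesz transform controls a square function that measures how far $\mu$ is from being homogeneous of degree $s$ about its own points.

The Second Main Proposition, proved in Section~\ref{secsecond} for all $s$ and $d$, bounds $\WW_s(\mu)$ by this square function. Jaye, Nazarov, and Tolsa \cite{JNT} proved such a bound for a different square function, building on a formula of Mattila and Preiss \cite{MP}. Our square function carries more information, and a pointwise argument suffices. It rests on the fact that a measure which is homogeneous about two points is invariant along the line joining them. Naber and Valtorta \cite{NV} estimate $\beta$ coefficients in a similar spirit.

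To reach singular measures without creating an error term, we use the First Main Proposition with an exponent $t<s$ and let $t\to s$. This is done in Section~\ref{secmain}. The results of \cite{DT}, \cite{NToV}, \cite{JNRT}, and \cite{OA} are not used.

The letter $C$ stands for a constant that may change from line to line. The notation $A\lesssim B$ means $A\leq CB$, and $A\approx B$ means that both $A\lesssim B$ and $B\lesssim A$.

\section{The Main Propositions and the proof of the theorems}\label{secmain}

\subsection{The square function}
For $\xi\in\C^d$ we write $\xi^2=\sum_j\xi_j^2$. Given a real function $\chi\in C_c^\infty((0,\infty))$ and a finite measure $\mu$, consider the smooth density
\begin{equation}\label{eqTheta}
\Theta^\chi(\xi,r)=\int_0^\infty\chi(\lambda)\Big(\frac\lambda{r^2}\Big)^{s/2}\int e^{-\lambda(z-\xi)^2/r^2}\,d\mu(z)\,\frac{d\lambda}\lambda,\qquad \xi\in\C^d,\ r>0.
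\end{equation}
It is an entire function of $\xi$. For $x\in\R^d$ we set
\begin{equation}\label{eqLambda}
\Lambda^\chi_x(\xi,r)=r\,\partial_r\Theta^\chi(\xi,r)+(\xi-x)\cdot\nabla_\xi\Theta^\chi(\xi,r),
\end{equation}
so that $\Lambda_x^\chi(x+rw,r)=r\frac d{dr}\big[\Theta^\chi(x+rw,r)\big]$ for $w\in\C^d$. Finally, let
$$\cS^s_{\chi,w}(\mu)=\int\!\!\int_0^\infty|\Lambda^\chi_x(x+rw,r)|^2\,\frac{dr}r\,d\mu(x).$$
We identify a function $f\geq0$ with the measure $f\,dx$. If $f\in L^1\cap L^\infty$, then $\RR^sf=K_s*f$ converges absolutely and is bounded.

\begin{mpropo}[First Main Proposition]\label{prop1}
Let $0<s<d$ with $\min(s,d-s)\leq11$. Let $\chi\in C_c^\infty((0,\infty))$, and let $w\in\C^d$ with $|w|\leq A$. Then every non-negative $f\in L^1(\R^d)\cap L^\infty(\R^d)$ satisfies
\begin{equation}\label{eqprop1}
\cS^s_{\chi,w}(f)\leq C\int|\RR^sf|^2f\,dx,
\end{equation}
where $C$ depends on $d$, $\chi$, and $A$, but not on $s$.
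\end{mpropo}

\begin{mpropo}[Second Main Proposition]\label{prop2}
Let $0<s<d$. There are $\chi_0,\chi_1,\chi_2\in C_c^\infty((0,\infty))$ and constants $A,C$, depending only on $d$ and $s$, such that every finite Radon measure $\mu$ in $\R^d$ satisfies
$$\WW_s(\mu)\leq C\max_{0\leq j\leq2}\;\sup_{|w|\leq A+1}\cS^s_{\chi_j,w}(\mu).$$
\end{mpropo}

\subsection{Approximation by smaller exponents}
In this subsection and the next one, norms and inner products of functions are those of $L^2(\mu)$, and $\|\mu\|$ is the total mass. We denote
$$F_r(x)=\int\frac{x-y}{\max(|x-y|,r)^{s+1}}\,d\mu(y).$$

\begin{lemma}\label{lemapprox}
Let $\mu$ be finite, with $M_s\mu\in L^2(\mu)$ and $\RR^s\mu\in L^2(\mu)$. Then:
\begin{itemize}
\item[(a)] $\|F_r\|\leq\|\RR^s\mu\|+C\|M_s\mu\|$ for all $r>0$.
\item[(b)] For $0<t<s$, the function $U_t(x)=\int|x-y|^{-t}d\mu(y)$ is in $L^2(\mu)$. Hence $\RR^t\mu=K_t*\mu$ converges absolutely $\mu$-a.e.
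\item[(c)] $\|\RR^t\mu\|\to\|\RR^s\mu\|$ as $t\uparrow s$.
\end{itemize}
\end{lemma}

\begin{proof}
Splitting into dyadic annuli gives $U_t\leq C(s,t)\,M_s\mu+\|\mu\|$, which proves (b). It also gives
\begin{equation}\label{eqnear}
\int_{|x-y|<\ve}|x-y|^{1-s}\,d\mu(y)\lesssim\ve\,M_s\mu(x)
\end{equation}
and
\begin{equation}\label{eqlip}
|F_r(x)-F_r(y)|\lesssim\frac{|x-y|}r\,M_s\mu(x)\quad\mbox{ if $|x-y|\leq r$.}
\end{equation}
Write $F=\RR^s\mu$. By \eqref{eqweak}, \eqref{eqnear}, and antisymmetry, every bounded Lipschitz vector field $\vphi$ satisfies
$$\langle F,\vphi\rangle=\frac12\iint K_s(x-y)\cdot(\vphi(x)-\vphi(y))\,d\mu(x)\,d\mu(y).$$
The same formula holds for $F_\ve$ with its own kernel, and therefore
\begin{equation}\label{eqdiff}
|\langle F-F_\ve,\vphi\rangle|\leq\iint_{|x-y|<\ve}\frac{|\vphi(x)-\vphi(y)|}{|x-y|^s}\,d\mu(x)\,d\mu(y).
\end{equation}
Taking $\vphi=F_r$ and using \eqref{eqnear} and \eqref{eqlip}, we get
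\begin{equation}\label{eqortho}
|\langle F-F_\ve,F_r\rangle|\lesssim\frac\ve r\,\|M_s\mu\|^2\quad\mbox{ for $0<\ve\leq r$.}
\end{equation}
The case $\ve=r$ yields (a). From (a) and \eqref{eqdiff} it follows that $F_\ve\to F$ weakly in $L^2(\mu)$ as $\ve\to0$.

Now let $t=s-\delta$. Since $\int_0^\infty\min(1,|x|/r)^{s+1}\,\delta r^{\delta-1}dr=\frac{s+1}{t+1}\,|x|^\delta$, we have
$$\frac{s+1}{t+1}\,\RR^t\mu=\int_0^\infty F_r\,\delta r^{\delta-1}\,dr.$$
The integral over $r>1$ tends to $0$ uniformly as $\delta\to0$, because $|F_r|\leq r^{-s}\|\mu\|$. For the remaining part, \eqref{eqortho} gives
\begin{align*}
\Big\|\int_0^1F_r\,\delta r^{\delta-1}dr\Big\|^2&=2\int_0^1\!\!\int_0^r\langle F_\ve,F_r\rangle\,\delta^2(\ve r)^{\delta-1}\,d\ve\,dr\\
&=\int_0^1\langle F,F_r\rangle\,2\delta r^{2\delta-1}dr+O\big(\delta\,\|M_s\mu\|^2\big).
\end{align*}
The probability measures $2\delta r^{2\delta-1}dr$ on $(0,1)$ concentrate at $0$ as $\delta\to0$. The function $\langle F,F_r\rangle$ is bounded and tends to $\|F\|^2$ as $r\to0$. This proves (c).
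\end{proof}

\subsection{Proof of Theorems \ref{teo1} and \ref{teo2}}
We write $s=n$ in the integer case. Fix a smooth probability density $\phi$ supported in the unit ball, and let $\phi_\ve=\ve^{-d}\phi(\cdot/\ve)$ and $f_\ve=\phi_\ve*\mu\in L^1\cap L^\infty$. For any $h\geq0$,
\begin{equation}\label{eqmoll}
\int h\,f_\ve\,dx=\iint h(x+\ve e)\,\phi(e)\,de\,d\mu(x).
\end{equation}
For each exponent $t$, the function $\Lambda^\chi_{x+\ve e}(x+\ve e+rw,r)$ associated with $f_\ve$ converges pointwise to the function $\Lambda_x^\chi(x+rw,r)$ associated with $\mu$. So by Fatou's lemma and Main Proposition \ref{prop1}, for $|w|\leq A+1$,
\begin{equation}\label{eqfatou}
\cS^t_{\chi,w}(\mu)\leq C\liminf_{\ve\to0}\int|\RR^tf_\ve|^2f_\ve\,dx\quad\mbox{ if $\min(t,d-t)\leq11$,}
\end{equation}
with $C$ independent of $t$.

Suppose that $s\leq11$ or $d-s<11$. Then \eqref{eqfatou} applies to all $t<s$ close to $s$. We have $|K_t*\phi_\ve(x+\ve e-y)|\lesssim|x-y|^{-t}$ for $|e|\leq1$. Hence $|\RR^tf_\ve(x+\ve e)|\lesssim U_t(x)$, and $\RR^tf_\ve(x+\ve e)\to\RR^t\mu(x)$ whenever $U_t(x)<\infty$. By \eqref{eqmoll}, Lemma \ref{lemapprox}(b), and dominated convergence, $\cS^t_{\chi,w}(\mu)\leq C\|\RR^t\mu\|^2$. The function \eqref{eqLambda} is continuous in the exponent. Thus Fatou's lemma and Lemma \ref{lemapprox}(c) give
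$$\cS^s_{\chi,w}(\mu)\leq C\,\|\RR^s\mu\|^2.$$
By Main Proposition \ref{prop2}, $\WW_s(\mu)\lesssim\|\RR^s\mu\|^2$. The converse estimate in Theorem \ref{teo2} follows from the result of \cite{ENV} quoted above, since $\|\RR^s\mu\|\leq\sup_\ve\|\RR^s_\ve\mu\|$ by \eqref{eqweak}.

If $d-s=11$, we take $t=s$ in \eqref{eqfatou}. For $|e|\leq1$,
$$\Big|K_s*\phi_\ve(z+\ve e)-\frac z{\max(|z|,\ve)^{s+1}}\Big|\lesssim\frac\ve{(\ve+|z|)^{s+1}},$$
and so $|\RR^sf_\ve(x+\ve e)-F_\ve(x)|\lesssim M_s\mu(x)$. By \eqref{eqmoll} and Lemma \ref{lemapprox}(a) we get $\cS^s_{\chi,w}(\mu)\lesssim\|\RR^s\mu\|^2+\|M_s\mu\|^2$, and we conclude as before. \qed

\subsection{Proof of the corollaries}
Assume (a) in Corollary \ref{coro1}. As $\mu$ has no atoms, $M_s\mu$ is bounded, by \cite[Part III, Proposition 1.4]{Da}. For a cube $Q$, the limit in \eqref{eqweak} exists for $\mu|_Q$ by antisymmetry and \eqref{eqnear}, and by (a) it defines a field with $\|\RR^s(\mu|_Q)\|^2_{L^2(\mu|_Q)}\lesssim\mu(Q)$. Theorems \ref{teo1} and \ref{teo2} applied to $\mu|_Q$ give (b). The implication (b)$\Rightarrow$(c) is known for all $0<s<d$. It is due to \cite{Gi} for integer $s$, and it follows from the method of \cite{MPV} otherwise; see \cite[Section 1]{JNT} for both statements in this form. Clearly (c) implies (a).

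In Corollary \ref{coro2}, the inequality $\gamma_s\gtrsim\dot C_{\frac23(d-s),\frac32}$ is proved in \cite{ENV}. Conversely, by Prat's theorem \cite{Pr} (see also \cite{Vo}), $E$ supports a measure $\mu$ with $\mu(E)\approx\gamma_s(E)$ and $M_s\mu\leq1$ such that $\RR^s_\mu$ has norm at most $1$ in $L^2(\mu)$. Theorem \ref{teo2} gives $\WW_s(\mu)\lesssim\mu(E)$. If $\mu\neq0$, Wolff's inequality \cite[Theorem 4.5.4]{AH} then yields
$$\dot C_{\frac23(d-s),\frac32}(E)\gtrsim\mu(E)^{3/2}\,\WW_s(\mu)^{-1/2}\gtrsim\mu(E).$$
This completes the proof. \qed

\section{The symmetrization identity}\label{secsym}

\subsection{Coordinates on triangles}
For a triangle with vertices $0,y,z$ we put
$$a=|y|^2,\qquad b=|z|^2,\qquad c=|y-z|^2,\qquad Z=y\cdot z,$$
and also $X=b-Z$ and $Y=a-Z$. Then $a=Y+Z$, $b=Z+X$, and $c=X+Y$. So permuting $a,b,c$ amounts to permuting $X,Y,Z$. The Gram determinant
$$\Delta=ab-Z^2=XY+YZ+ZX$$
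is symmetric. The non-degenerate triangles correspond to the open convex cone $\cC=\{a>0,\ \Delta>0\}$ of positive definite $2\times2$ matrices. For a function $h$ on $\cC$, we denote by $\Sym h$ its average over the six permutations of $a,b,c$. Unless we say otherwise, partial derivatives refer to the coordinates $(a,b,Z)$, with $c=a+b-2Z$.

Write $\ff j=l(l-1)\cdots(l-j+1)$, and consider the polynomial
\begin{equation}\label{eqT}
T_*(l,\omega)=1419\,\ff3+177\,\ff4+12\,\ff5+\big(384-189\,\ff2-12\,\ff3\big)\,\omega+8\,l\,\omega^2.
\end{equation}
The aim of this section is to prove the following.

\begin{mlemma}\label{mainlemma}
We have $T_*(l,\omega)\geq1$ for all integers $l\geq0$ and all $\omega\geq1$. Moreover, there is a function $\cK$ on $\cC$ such that:
\begin{itemize}
\item[(a)] $(abc)^6\,\cK$ is a homogeneous polynomial of degree $7$ in $a,b,c$.
\item[(b)] $\Sym\cK=15360\,\Sym\big(Z\,(ab)^{-6}\big)$.
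\item[(c)] The term of degree $l$ in the Taylor series of $\cK$ in $Z$ is
\begin{equation}\label{eqKl}
\cK_l=\frac1{4\pi}\int_\R\tau^2\,T_*(l,1+\tau^2)\,|\Gamma(\eta-6)|^2\;\frac{(2Z)^l}{l!}\,a^{-\eta}\,b^{-\bar\eta}\,d\tau,\qquad\eta=\frac{l+11+i\tau}2.
\end{equation}
\end{itemize}
\end{mlemma}

Note that $Z(ab)^{-6}=K_{11}(y)\cdot K_{11}(z)$, and that each kernel $Z^la^{-\eta}b^{-\bar\eta}$ is positive definite in $(y,z)$.

\subsection{The positivity of $T_*$}
For $l=0,1,2$, the polynomial $T_*$ equals $384\omega$, $384\omega+8\omega^2$, and $6\omega+16\omega^2$, respectively. For $l\geq3$ we write $T_*=P(l)-Q(l)\,\omega+8l\omega^2$, with
$$P(l)=l(l-1)(l-2)(12l^2+93l+1032),\qquad Q(l)=12l^3+153l^2-165l-384.$$
Minimizing in $\omega$ gives $T_*\geq J(l)/(32l)$, where
\begin{align*}
J(l)&=32\,l\,P(l)-Q(l)^2\\
&=240l^6-1848l^5+5415l^4-33414l^3+156327l^2-126720l-147456.
\end{align*}
Now $J(3)=141660$, $J(4)=185328$, and
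$$J(5+k)=240k^6+5352k^5+49215k^4+212886k^3+407367k^2+363000k+309744.$$
Hence $J(l)\geq32l$ for all integers $l\geq3$, and the first assertion of the Main Lemma follows.

\subsection{Kernels with polynomial symbols}
Let $S$ be a polynomial in $l$ and $\tau^2$ which vanishes at $(l,\tau)=(1,0)$. We associate with it the formal power series in $Z$
$$\sH[S]=\sqrt{ab}\,\sum_{l\geq0}\frac1{l!}\Big(\frac{2Z}{\sqrt{ab}}\Big)^l\,\frac1{4\pi}\int_\R S(l,\tau)\,\Big|\Gamma\Big(\frac{l-1+i\tau}2\Big)\Big|^2\Big(\frac ab\Big)^{-i\tau/2}d\tau.$$
The integrands are bounded and decay exponentially in $\tau$. If $D=a\partial_a-b\partial_b$, then
\begin{equation}\label{eqrules}
\sH[l\,S]=Z\partial_Z\sH[S],\qquad\sH[\tau^2S]=-D^2\sH[S].
\end{equation}
By the beta integral and Fourier inversion, for $N>0$,
$$\Big(\frac{\sqrt{ab}}{a+b}\Big)^N=\frac1{4\pi\Gamma(N)}\int_\R\Big|\Gamma\Big(\frac{N+i\tau}2\Big)\Big|^2\Big(\frac ab\Big)^{-i\tau/2}d\tau.$$
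We insert this in the expansion $1/c=\sum_{l\geq0}(2Z)^l(a+b)^{-l-1}$. For $S_1=(l-1)^2+\tau^2$ and $S_2=l(l-1)$ we obtain
\begin{equation}\label{eqbase}
\sH[S_1]=\frac{4ab}c,\qquad\sH[S_2]=\frac{4Z^2}c.
\end{equation}

From now on we write $\omega=1+\tau^2$ and $\sG[T]=\sH[\tau^2\,T(l,\omega)]$. We are going to compute $\sG$ on each term of \eqref{eqT}. All the resulting series are expansions of rational functions whose denominators are powers of $c$, so they converge in $\cC$.

We have $\tau^2l=l\,S_1-(l-1)S_2$ and $\omega=S_1-S_2+l$. Thus \eqref{eqrules} and \eqref{eqbase} give
$$\sG[l]=\frac{8Z\Delta}{c^2}-\frac{4Z^2}c,\qquad\sG[\omega]=-D^2\Big(\frac{4\Delta}c\Big)+\sG[l],\qquad\sG[\omega^2]=(1-D^2)\,\sG[\omega].$$
The operator $D$ annihilates $Z$ and $\Delta$. Also, $(Dc)^2=(a-b)^2=c^2+4Zc-4\Delta$ and $D^2c=c+2Z$. Therefore
$$D^2c^{-j}=j^2c^{-j}+2j(2j+1)\,Z\,c^{-j-1}-4j(j+1)\,\Delta\,c^{-j-2},$$
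and we find
\begin{align*}
\sG[\omega]&=4\Big(\frac{8\Delta^2}{c^3}-\frac{4Z\Delta}{c^2}-\frac{\Delta+Z^2}c\Big),\\
\sG[\omega^2]&=24\Big(\frac{64\Delta^3}{c^5}-\frac{72Z\Delta^2}{c^4}+\frac{12Z^2\Delta-12\Delta^2}{c^3}+\frac{3Z\Delta+Z^3}{c^2}\Big).
\end{align*}

Next we pass to the variables $u=Z/c$ and $v=XY/c^2$, in which $\Delta=c^2(u+v)$. Since $\partial_Zc=-2$ and $\partial_Z(XY)=-c$,
\begin{equation}\label{eqdZ}
\partial_Z\big(c^e\,u^jv^k\big)=c^{e-1}\big(j\,u^{j-1}v^k-k\,u^jv^{k-1}+2(j+2k-e)\,u^jv^k\big).
\end{equation}
By \eqref{eqrules}, $\sG[\ff{j+1}\,T]=Z^{j+1}\partial_Z\big(Z^{-j}\,\sG[\ff j\,T]\big)$. Repeated use of \eqref{eqdZ} now gives the following formulas, the first one by induction on $j\geq1$:
\begin{align*}
\sG[\ff j]&=2^j(j-1)!\;c\,u^j\,(4jv+2u-j+1),\\
\sG[\omega]&=4c\,(8v^2+12uv+3u^2-v-u),\\
\sG[l\,\omega]&=24c\,u\,(8v^2+8uv+u^2-v-u),\\
\sG[\ff2\,\omega]&=96c\,u^2(16v^2+12uv+u^2-3v-2u),\\
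\sG[\ff3\,\omega]&=96c\,u^3(160v^2+96uv+6u^2-38v-18u+1),\\
\sG[\omega^2]&=24c\,(64v^3+120uv^2+60u^2v+5u^3-12v^2-21uv-9u^2),\\
\sG[l\,\omega^2]&=24c\,u\,(640v^3+960uv^2+360u^2v+20u^3\\
&\hspace{4cm}-144v^2-204uv-63u^2+3v+3u).
\end{align*}
Adding them with the coefficients in \eqref{eqT}, we obtain $\sG[T_*]=96\,c\,\Pi(u,v)$, where
\begin{equation}\label{eqPi}
\begin{split}
\Pi(u,v)={}&-16u+54u^2-233u^3+9u^4-102u^5+192u^6\\
&+v\,(-16+198u+159u^2+1746u^3+1680u^4+1920u^5)\\
&+v^2(128-288u-1104u^2-1920u^3)+1280\,uv^3.
\end{split}
\end{equation}

\subsection{End of the proof of Main Lemma \ref{mainlemma}}
We define
$$\cK=(ab)^{-6}\,\sG[T_*]=96\,(abc)^{-6}\,c^7\,\Pi(u,v).$$
Property (c) is a restatement of the definition of $\sG$. Every monomial $u^jv^k$ in \eqref{eqPi} has $j+2k\leq7$, and
\begin{equation}\label{eqmono}
c^7u^jv^k=Z^j(XY)^k(X+Y)^{7-j-2k}.
\end{equation}
This gives (a).

Since $15360=96\cdot160$, property (b) says that the polynomial $c^7(\Pi-160u)$ in $X,Y,Z$ has zero symmetrization. In other words, for each unordered triple of exponents, the coefficients of the monomials with those exponents must add up to zero. The triple $(7,0,0)$ does not occur. By \eqref{eqPi}, \eqref{eqmono}, and the binomial formula, the sums for the other triples are
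\begin{align*}
(6,1,0):&\quad -2\cdot176+2\cdot192-2\cdot16,\\
(5,2,0):&\quad 2\cdot54-2\cdot102-10\cdot16+2\cdot128,\\
(4,3,0):&\quad -2\cdot233+2\cdot9-20\cdot16+6\cdot128,\\
(5,1,1):&\quad -12\cdot176-2\cdot102+2\cdot198+1920,\\
(4,2,1):&\quad -30\cdot176+10\cdot54+6\cdot9+8\cdot198+2\cdot159+2\cdot1680-2\cdot288,\\
(3,3,1):&\quad -20\cdot176-8\cdot233+6\cdot198+2\cdot1746-2\cdot288+1280,\\
(3,2,2):&\quad 20\cdot54-6\cdot233+6\cdot159+2\cdot1746-2\cdot1104-1920.
\end{align*}
All seven sums vanish. \qed

\begin{rem}
Condition (b) is a finite linear system for the coefficients of the symbol, and $T_*$ was chosen among its solutions so as to be positive. For smaller exponents the solutions are simpler. For example, with $T=\ff3+\omega$ the formulas above give $\Sym\big((ab)^{-4}\sG[T]\big)=24\Sym\big(Z(ab)^{-4}\big)$, which corresponds to $s=7$.
\end{rem}

\section{The proof of the First Main Proposition}\label{secfirst}

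\subsection{Reductions}
We may assume that $f\in C_c^\infty$. Indeed, take uniformly bounded non-negative $f_j\in C_c^\infty$ with $f_j\to f$ in $L^1$ and a.e. Then $\RR^sf_j\to\RR^sf$ uniformly, and Fatou's lemma applies to the left hand side of \eqref{eqprop1}.

\begin{lemma}\label{lemdim}
Let $0<s<d$. If \eqref{eqprop1} holds with constant $C$ for one of the pairs $(d+1,s+1)$ or $(d+1,s)$, then it holds for the pair $(d,s)$ with constant $\pi C$.
\end{lemma}

\begin{proof}
Fix $0\leq g\in C_c^\infty(\R)$ with $\int g=1$. In $\R^{d+1}$ we use the same $\chi$ and the vector $(w,0)$.

In the first case, let $f_L(x,x')=f(x)\,g(x'/L)$. Then
$$\RR^{s+1}f_L(x,Lx')=\iint\frac{(x-y,\,t)}{(|x-y|^2+t^2)^{(s+2)/2}}\,f(y)\,g\Big(x'-\frac tL\Big)\,dt\,dy.$$
As $L\to\infty$, this converges boundedly to $\kappa\,g(x')\,(\RR^sf(x),0)$, where $\kappa=\int(1+t^2)^{-(s+2)/2}dt\leq\pi$. So
$$\frac1L\int|\RR^{s+1}f_L|^2f_L\to\kappa^2\int g^3\int|\RR^sf|^2f.$$
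The density \eqref{eqTheta} of $f_L$, with exponent $s+1$, at the point $((x+rw,Lx'),r)$ converges to $\sqrt\pi\,g(x')\,\Theta^\chi(x+rw,r)$, together with its derivative in $r$. By Fatou's lemma,
$$\pi\int g^3\;\cS^s_{\chi,w}(f)\leq\liminf_{L\to\infty}\frac1L\,\cS^{s+1}_{\chi,(w,0)}(f_L),$$
and the claim follows.

In the second case, use the function $f(x)\,\ve^{-1}g(x'/\ve)$ and let $\ve\to0$. Its Riesz transform at $(x,\ve x')$ converges boundedly to $(\RR^sf(x),0)$, because $s<d$. Its density \eqref{eqTheta} at $((x+rw,\ve x'),r)$ converges to $\Theta^\chi(x+rw,r)$, together with the derivative in $r$. We conclude in the same way.
\end{proof}

The first move in the lemma raises $s$ and preserves $d-s$, while the second one raises $d-s$ and preserves $s$. After a bounded number of moves we may therefore assume that
$$d\geq23\qquad\mbox{and}\qquad10\leq\sigma\leq11,\quad\mbox{ where either $\sigma=s$ or $\sigma=d-s$.}$$
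We refer to these as the \emph{direct case} and the \emph{dual case}, and we set $m=11-\sigma\in[0,1]$. All the constants below are uniform in $\sigma$.

\subsection{The trilinear form}
Let $\hat f(y)=\int f(x)e^{-ix\cdot y}dx$. For $x\in\R^d$ we define
$$d\nu_x(y)=f(x+y)\,dy\ \mbox{ in the direct case,}\qquad d\nu_x(y)=e^{ix\cdot y}\hat f(y)\,dy\ \mbox{ in the dual case.}$$
These densities are bounded in $L^1\cap L^\infty$, uniformly in $x$. We regard a function $h$ on $\cC$ as a function of $(y,z)$, and we set
$$B_x(h)=\iint h(y,z)\,d\nu_x(y)\,d\overline{\nu_x}(z),\qquad B(h)=\int B_x(h)\,f(x)\,dx.$$
Denote
$$\rho=\min(a,\,b,\,a+b-2|Z|)=\min\big(|y|^2,|z|^2,|y-z|^2,|y+z|^2\big).$$
Since $d>22\geq2\sigma$, the integrals above converge absolutely if $|h|\lesssim\rho^{-\sigma}$.

In the direct case, $B(h)$ is the integral of $h$ against $f(x_1)f(x_2)f(x_3)$, where $a,b,c$ are the squared sides of the triangle $x_1x_2x_3$. In the dual case,
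$$B(h)=\iint h(y,z)\,\hat f(y)\,\hat f(-z)\,\hat f(z-y)\,dy\,dz,$$
and $a,b,c$ are the squared lengths of the three vectors $y$, $-z$, $z-y$, whose sum is zero. So in both cases
\begin{equation}\label{eqBsym}
B(h)=B(\Sym h).
\end{equation}
Moreover,
\begin{equation}\label{eqBriesz}
B\big(Z(ab)^{-(\sigma+1)/2}\big)=\int\Big|\int K_\sigma\,d\nu_x\Big|^2f(x)\,dx\approx\int|\RR^sf|^2f\,dx.
\end{equation}
This is clear in the direct case. In the dual case it follows from the formula
$$\widehat{K_s}=-i\,2^{d-s}\pi^{d/2}\,\frac{\Gamma((d-s+1)/2)}{\Gamma((s+1)/2)}\,K_{d-s}.$$

\subsection{Lowering the homogeneity}
We need an operator that commutes with $\Sym$, preserves positive definiteness, and turns the exponent $11$ into $\sigma$. It will imitate the integration over $m$ additional dimensions.

Let $\Box=\partial_a\partial_b-\frac14\partial_Z^2$. In the coordinates $(a,b,c)$ this operator is $\partial_a\partial_b+\partial_b\partial_c+\partial_c\partial_a$, so it commutes with the permutations. For $g\in\cC$ we define
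$$I_mh(g)=\frac1{\kappa_m}\int_\cC(\Box h)(g+g')\,\Delta(g')^{\frac{m-1}2}\,dg',\qquad\kappa_m=\int_\cC e^{-a-b}\,\Delta^{\frac{m-1}2}\,dg,$$
where $dg=da\,db\,dZ$. Then $I_m$ commutes with the permutations too.

Concerning convergence, note that $\rho(g+g')\geq\rho(g)$, and that the measure $\Delta^{(m-1)/2}dg$ gives mass $CR^{m+2}$ to $\cC\cap\{a+b\leq R\}$. Therefore the function $\Psi=\rho^{-8}(a+b)^{-5}$ satisfies
\begin{equation}\label{eqmajor}
\int_\cC\Psi(g+g')\,\Delta(g')^{\frac{m-1}2}\,dg'\lesssim\rho^{-8}(a+b)^{m-3}\leq\rho^{-\sigma}.
\end{equation}
Thus all the integrals in $B_x(I_mh)$ and $B(I_mh)$ converge absolutely when $|\Box h|\lesssim\Psi$.

For $l\geq0$ and $\tau\in\R$, we put
$$\zeta_l=\frac{l+\sigma+i\tau}2,\qquad\Phi_l(x,\tau)=\Gamma(\zeta_l)\int y^{\otimes l}\,|y|^{-2\zeta_l}\,d\nu_x(y).$$
Tensors are given the Hilbert--Schmidt norm, so that
\begin{equation}\label{eqsquare}
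|\Gamma(\zeta_l)|^2\,B_x\big(Z^la^{-\zeta_l}b^{-\bar\zeta_l}\big)=|\Phi_l(x,\tau)|^2.
\end{equation}

\begin{lemma}\label{lemIm}
Let $\eta=(l+11+i\tau)/2$. Then $|\Box(Z^la^{-\eta}b^{-\bar\eta})|\lesssim|\eta|^2\,\Psi$, and
\begin{equation}\label{eqIm}
I_m\Big(\frac{(2Z)^l}{l!}\,a^{-\eta}b^{-\bar\eta}\Big)=\sum_{k+2j=l}\frac{(m/2)_j}{j!}\,\frac{|\Gamma(\zeta_k)|^2}{|\Gamma(\eta)|^2}\,\frac{(2Z)^k}{k!}\,a^{-\zeta_k}b^{-\bar\zeta_k},
\end{equation}
where $(m/2)_j=\frac m2(\frac m2+1)\cdots(\frac m2+j-1)\geq0$ and $(m/2)_0=1$.
\end{lemma}

\begin{proof}
The first assertion holds because $Z^2\leq ab$ and $(ab)^{-13/2}\lesssim\Psi$.

Let $p,q>0$ and $\gamma^2<pq$, and consider $h=e^{-pa-qb+2\gamma Z}$. Then $\Box h=(pq-\gamma^2)h$. Viewing $g\in\cC$ as a matrix, we have $h=e^{-\tr(Ng)}$, where $N$ is positive definite and $\det N=pq-\gamma^2$. The substitution $g\mapsto N^{-1/2}gN^{-1/2}$ has Jacobian $(\det N)^{-3/2}$, and so
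$$\int_\cC h\,\Delta^{\frac{m-1}2}\,dg=\kappa_m\,(pq-\gamma^2)^{-1-m/2}.$$
Hence $I_mh=(pq-\gamma^2)^{-m/2}h$. Comparing the coefficients of $\gamma^l$ we get
$$I_m\Big(\frac{(2Z)^l}{l!}\,e^{-pa-qb}\Big)=\sum_{k+2j=l}\frac{(m/2)_j}{j!}\,(pq)^{-\frac m2-j}\,\frac{(2Z)^k}{k!}\,e^{-pa-qb}.$$
We multiply by $|\Gamma(\eta)|^{-2}p^{\eta-1}q^{\bar\eta-1}$ and integrate in $p,q>0$. Fubini's theorem applies by \eqref{eqmajor}, since
$$\iint\big|\Box(Z^le^{-pa-qb})\big|\,(pq)^{\operatorname{Re}\eta-1}\,dp\,dq\leq C(l)\,(ab)^{-13/2}.$$
As $\eta-\frac m2-j=\zeta_k$, we obtain \eqref{eqIm}.
\end{proof}

\begin{lemma}\label{lemsos}
Let
$$E(x)=\sum_{l\geq0}\frac1{l!}\int_\R\frac{\tau^2}{(1+\tau^2)^6}\,|\Phi_l(x,\tau)|^2\,d\tau.$$
Then $\int E\,f\,dx\lesssim\int|\RR^sf|^2f\,dx$.
\end{lemma}

\begin{proof}
First we check that
\begin{equation}\label{eqsumbox}
\sum_{l\geq0}|\Box\cK_l|\lesssim\Psi.
\end{equation}
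By Main Lemma \ref{mainlemma}(a), both $\partial_a\partial_b\cK$ and $\partial_Z^2\cK$ are linear combinations of monomials $a^{-q_1}b^{-q_2}c^{-q_3}$ with $-1\leq q_j\leq8$ and $q_1+q_2+q_3=13$. Expand such a monomial in powers of $Z$ and take the absolute value of each term. The result is the same monomial with $c$ replaced by one of the two numbers $c'=a+b\pm2Z$. Now $a,b,c'$ are the squared sides of a triangle. The two largest are comparable to $a+b$, and the smallest is at least $\rho$. So the monomial is at most $C\Psi$, and \eqref{eqsumbox} follows.

By \eqref{eqmajor} and \eqref{eqsumbox}, $B_x(I_m\cK)=\sum_lB_x(I_m\cK_l)$. For each $l$, the first assertion of Lemma \ref{lemIm} and the exponential decay of $|\Gamma(\eta-6)|$ allow us to move $I_m$ and $B_x$ inside the integral \eqref{eqKl}. By \eqref{eqsquare}, every term of \eqref{eqIm} then gives a non-negative contribution. Keeping only the terms with $j=0$ and using $T_*\geq1$, we get
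$$B_x(I_m\cK)\geq\frac1{4\pi}\sum_{l\geq0}\frac{2^l}{l!}\int_\R\tau^2\,\frac{|\Gamma(\eta-6)|^2}{|\Gamma(\eta)|^2}\,|\Phi_l(x,\tau)|^2\,d\tau\gtrsim E(x).$$
In the last step we used that
$$\frac{|\Gamma(\eta)|^2}{|\Gamma(\eta-6)|^2}=\prod_{j=1}^6|\eta-j|^2\leq|\eta|^{12}\lesssim2^l\,(1+\tau^2)^6.$$

On the other hand, by \eqref{eqBsym}, Main Lemma \ref{mainlemma}(b), and \eqref{eqIm} with $l=1$ and $\tau=0$,
$$B(I_m\cK)=15360\,B\big(I_m(Z(ab)^{-6})\big)=15360\,\frac{\Gamma(\frac{\sigma+1}2)^2}{\Gamma(6)^2}\,B\big(Z(ab)^{-(\sigma+1)/2}\big).$$
The lemma follows from \eqref{eqBriesz}.
\end{proof}

\subsection{The estimate of the square function}
In view of Lemma \ref{lemsos}, the next result completes the proof of Main Proposition \ref{prop1}.

\begin{lemma}
For all $x\in\R^d$ and $|w|\leq A$,
$$\int_0^\infty|\Lambda^\chi_x(x+rw,r)|^2\,\frac{dr}r\leq C(d,\chi,A)\,E(x).$$
\end{lemma}

\begin{proof}
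Consider functions of the form
$$h(r)=r^{-\sigma}\int\psi\Big(\frac yr\Big)\,d\nu_x(y),\qquad\psi(y)=\int_0^\infty e^{-\lambda|y|^2+\alpha(\lambda)\,w\cdot y}\,\tilde\chi(\lambda)\,d\lambda.$$
In the direct case we have $\Theta^\chi(x+rw,r)=h(r)$, with $\alpha(\lambda)=2\lambda$ and $\tilde\chi(\lambda)=\chi(\lambda)\lambda^{s/2-1}e^{-\lambda w^2}$. In the dual case, Fourier inversion gives
$$\Theta^\chi(x+rw,r)=\frac{r^\sigma}{(2\pi)^d}\int_0^\infty\chi(\lambda)\,\lambda^{s/2-1}\Big(\frac\pi\lambda\Big)^{d/2}\int e^{-r^2|y|^2/(4\lambda)+ir\,w\cdot y}\,d\nu_x(y)\,d\lambda.$$
After the substitution $\lambda\mapsto1/(4\lambda)$, this equals $h(1/r)$ with $\alpha\equiv i$. In both cases the support of $\tilde\chi$ lies in a compact subinterval of $(0,\infty)$ determined by $\chi$, and $\|\tilde\chi\|_{C^6}\leq C(d,\chi,A)$. The integral to be estimated is $\int_0^\infty|rh'(r)|^2\,dr/r$.

Expanding $e^{\alpha(\lambda)w\cdot y/r}$ in a power series and integrating first in $r$, we find
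$$\hat h(\tau):=\int_0^\infty h(r)\,r^{-i\tau}\,\frac{dr}r=\frac12\sum_{l\geq0}\frac{e_l(\tau)}{l!}\;w^{\otimes l}\cdot\Phi_l(x,\tau),$$
where
$$e_l(\tau)=\int\alpha(\lambda)^l\,\tilde\chi(\lambda)\,\lambda^{-\zeta_l}\,d\lambda.$$
The interchange is legitimate, because the same computation with absolute values gives at most $C\int|y|^{-\sigma}d|\nu_x|(y)<\infty$. Six integrations by parts show that $|e_l(\tau)|\leq C^{l+1}(1+\tau^2)^{-3}$. Since $\sum_l(CA)^{2l}/l!<\infty$, the Cauchy--Schwarz inequality yields
$$|\hat h(\tau)|^2\lesssim\frac1{(1+\tau^2)^6}\sum_{l\geq0}\frac{|\Phi_l(x,\tau)|^2}{l!}.$$
Finally, by Plancherel's theorem in the variable $\log r$,
\[\int_0^\infty|rh'(r)|^2\,\frac{dr}r=\frac1{2\pi}\int_\R\tau^2\,|\hat h(\tau)|^2\,d\tau\lesssim E(x).\qedhere\]
\end{proof}

\section{The proof of the Second Main Proposition}\label{secsecond}

In this section $0<s<d$ is arbitrary and $\mu$ is any non-zero finite Radon measure. Fix a smooth $\chi_0\geq0$ supported in $[1,2]$ with $\int\chi_0\,d\lambda/\lambda=1$, and let
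$$\chi_1(\lambda)=2\lambda\,\chi_0'(\lambda),\qquad\chi_2(\lambda)=\frac{\chi_0(\lambda)}{2\lambda}.$$
The substitution $\lambda=tr^2$ in \eqref{eqTheta} shows that $\Theta^{\chi_1}=r\partial_r\Theta^{\chi_0}$. For a constant $A\geq1$ to be chosen below, we denote
$$N(x,r)=|\Lambda^{\chi_0}_x(x,r)|+|\Lambda^{\chi_1}_x(x,r)|+\sup_{\xi\in B(x,Ar)}r\,|\nabla_\xi\Lambda^{\chi_2}_x(\xi,r)|.$$
For $x$ in the support of $\mu$, we also set
$$\widetilde N(x,r)^2=N(x,r)^2+\frac1{\mu(B(x,r))}\int_{B(x,Ar)}N(y,r)^2\,d\mu(y).$$

\begin{lemma}\label{lemN}
We have
$$\int\!\!\int_0^\infty\widetilde N(x,r)^2\,\frac{dr}r\,d\mu(x)\leq C(d,A)\max_{0\leq j\leq2}\;\sup_{|w|\leq A+1}\cS^s_{\chi_j,w}(\mu).$$
\end{lemma}

\begin{proof}
The ball $B(y,Ar)$ can be split into $C(d,A)$ sets of diameter less than $r$. Hence
$$\int_{B(y,Ar)}\frac{d\mu(x)}{\mu(B(x,r))}\leq C(d,A),$$
and by Fubini's theorem $\int\widetilde N(x,r)^2d\mu(x)\lesssim\int N(x,r)^2d\mu(x)$. The functions $w\mapsto\Lambda_x^{\chi_j}(x+rw,r)$ are entire, so the Cauchy estimates give
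$$N(x,r)^2\lesssim\sum_{j=0}^2\int_{w\in\C^d,\,|w|\leq A+1}|\Lambda_x^{\chi_j}(x+rw,r)|^2\,dw.$$
It remains to integrate in $x$ and $r$.
\end{proof}

Thus it suffices to bound the integrand of $\WW_s(\mu)$ pointwise by $C\widetilde N(x,r)^2$.

\subsection{The matrix of second moments}
Fix $x$ in the support of $\mu$ and $r>0$. Write $\Theta=\Theta^{\chi_0}(x,r)$, and observe that
\begin{equation}\label{eqdens}
\theta^s_\mu(x,r)\leq e^2\,\Theta.
\end{equation}
Let $\E$ denote the expectation with respect to the probability measure
$$\frac1\Theta\,\chi_0(\lambda)\Big(\frac\lambda{r^2}\Big)^{s/2}e^{-\lambda|y-x|^2/r^2}\,d\mu(y)\,\frac{d\lambda}\lambda,$$
and put
$$V=\sqrt{2\lambda}\;\frac{y-x}r,\qquad\Sigma=\E\,[V\otimes V].$$
We denote by $\ell_1\geq\dots\geq\ell_d\geq0$ the eigenvalues of $\Sigma$.

\begin{lemma}
The following estimates hold:
\begin{align}
\Theta\,|\tr\Sigma-s|&\leq N(x,r),\label{eqm1}\\
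\Theta\,\big|\E\big[(|V|^2-s)^2-2|V|^2\big]\big|&\leq N(x,r),\label{eqm2}\\
\Theta\,\Big|(I-\Sigma)\,\frac{y-x}r\Big|&\leq N(x,r)+N(y,r)\quad\mbox{ for all $y\in B(x,Ar)$.}\label{eqm3}
\end{align}
\end{lemma}

\begin{proof}
Differentiating \eqref{eqTheta}, we find
\begin{align*}
\Lambda_x^{\chi_0}(x,r)&=r\partial_r\Theta^{\chi_0}(x,r)=\Theta\,\E\big[|V|^2-s\big],\\
\Lambda_x^{\chi_1}(x,r)&=(r\partial_r)^2\Theta^{\chi_0}(x,r)=\Theta\,\E\big[(|V|^2-s)^2-2|V|^2\big].
\end{align*}
This gives \eqref{eqm1} and \eqref{eqm2}. In the same way, $r^2\,\nabla^2_\xi\Theta^{\chi_2}(x,r)=\Theta\,(\Sigma-I)$. By \eqref{eqLambda},
$$\Lambda^{\chi_2}_x(\xi,r)-\Lambda^{\chi_2}_y(\xi,r)=(y-x)\cdot\nabla_\xi\Theta^{\chi_2}(\xi,r).$$
Taking the gradient in $\xi$ at the point $\xi=x$, which belongs to $B(x,Ar)\cap B(y,Ar)$, we obtain \eqref{eqm3}.
\end{proof}

\subsection{The integer case}
Let $s=n$ and take $A=1$. We claim that
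\begin{equation}\label{eqpoint1}
\beta^n_{2,\mu}(x,r)^2\,\theta^n_\mu(x,r)\lesssim\widetilde N(x,r)^2.
\end{equation}
The left hand side is at most $\theta^n_\mu(x,r)^2$. So by \eqref{eqdens} we may assume that $N(x,r)\leq\Theta/2$. Then $\tr\Sigma\leq n+\frac12$ by \eqref{eqm1}, and consequently
$$\ell_j\leq\frac{n+1/2}{n+1}=1-\frac1{2n+2}\quad\mbox{ for all $j\geq n+1$.}$$
Let $L$ be the $n$-plane through $x$ spanned by orthonormal eigenvectors for $\ell_1,\dots,\ell_n$. Then
$$\dist(y,L)\leq(2n+2)\,|(I-\Sigma)(y-x)|.$$
By \eqref{eqm3},
$$\beta^n_{2,\mu}(x,r)^2\,\theta^n_\mu(x,r)\lesssim\frac{\theta^n_\mu(x,r)^2}{\Theta^2}\,\frac1{\mu(B(x,r))}\int_{B(x,r)}\big(N(x,r)+N(y,r)\big)^2\,d\mu(y).$$
Together with \eqref{eqdens}, this proves \eqref{eqpoint1}.

\subsection{The non-integer case}
We claim that there are $A\geq1$ and $\ve\in(0,1)$, depending only on $d$ and $s$, such that
\begin{equation}\label{eqpoint2}
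\widetilde N(x,r)\geq\ve\,\Theta.
\end{equation}
By \eqref{eqdens}, this gives $\theta^s_\mu(x,r)^2\lesssim\widetilde N(x,r)^2$.

Suppose that \eqref{eqpoint2} fails. The implicit constants below do not depend on $A$ or $\ve$. By \eqref{eqm1} and \eqref{eqm2},
$$|\tr\Sigma-s|\leq\ve,\qquad\|I-\Sigma\|\lesssim1,\qquad\E\,|V|^4\lesssim1.$$
By \eqref{eqdens}, the distribution of $y$ under $\E$ is at most $C\mu/\mu(B(x,r))$. Hence \eqref{eqm3} implies that
$$\E\big[|(I-\Sigma)V|^2\,\mathbf 1_{B(x,Ar)}(y)\big]\lesssim\frac{\widetilde N(x,r)^2}{\Theta^2}\leq\ve^2.$$
For $y\notin B(x,Ar)$ we have $|V|\geq A$, and so $|(I-\Sigma)V|^2\lesssim A^{-2}|V|^4$. Altogether,
$$\sum_{j=1}^d\ell_j(1-\ell_j)^2=\E\,|(I-\Sigma)V|^2\lesssim\ve^2+A^{-2}.$$
Since $\dist(\ell_j,\{0,1\})^3\leq\ell_j(1-\ell_j)^2$ and $|\sum_j\ell_j-s|\leq\ve$, we deduce that
$$\dist(s,\mathbb Z)\leq\ve+C\,(\ve^2+A^{-2})^{1/3}.$$
This is false if $\ve$ is small enough and $A$ is large enough, which proves \eqref{eqpoint2}.

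In both cases the integrand of $\WW_s(\mu)$ is at most $C\widetilde N(x,r)^2$, and Main Proposition \ref{prop2} follows from Lemma \ref{lemN}. \qed

\begin{thebibliography}{NToV}

\bibitem[AH]{AH} D.R. Adams and L.I. Hedberg. {\em Function spaces and potential theory.} Grundlehren Math. Wiss. 314, Springer, Berlin, 1996.

\bibitem[AT]{AT} J. Azzam and X. Tolsa. {\em Characterization of $n$-rectifiability in terms of Jones' square function: Part II.} Geom. Funct. Anal. 25 (2015), 1371--1412.

\bibitem[BV]{BV} C. Bachoc and F. Vallentin. {\em New upper bounds for kissing numbers from semidefinite programming.} J. Amer. Math. Soc. 21 (2008), 909--924.

\bibitem[BFG+]{BFG} D. Bilyk, D. Ferizovi\'c, A. Glazyrin, R. Matzke, J. Park, and O. Vlasiuk. {\em Potential theory with multivariate kernels.} arXiv:2104.03410.

\bibitem[CW]{CW} H. Cohn and J. Woo. {\em Three-point bounds for energy minimization.} J. Amer. Math. Soc. 25 (2012), 929--958.

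\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa. {\em The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem.} arXiv:2402.08615.

\bibitem[Da]{Da} G. David. {\em Wavelets and singular integrals on curves and surfaces.} Lecture Notes in Math. 1465, Springer, Berlin, 1991.

\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov, and A. Volberg. {\em Vector-valued Riesz potentials: Cartan-type estimates and related capacities.} Proc. Lond. Math. Soc. 101 (2010), 727--758.

\bibitem[Ei]{Ei} S. Eilertsen. {\em On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian.} Ark. Mat. 38 (2000), 53--75.

\bibitem[Fa]{Fa} H.M. Farag. {\em The Riesz kernels do not give rise to higher dimensional analogues of the Menger--Melnikov curvature.} Publ. Mat. 43 (1999), 251--260.

\bibitem[Gi]{Gi} D. Girela-Sarri\'on. {\em Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\R^d$.} J. Anal. Math. 137 (2019), 339--372.

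\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M.C. Reguera, and X. Tolsa. {\em The Riesz transform of codimension smaller than one and the Wolff energy.} Mem. Amer. Math. Soc. 266 (2020), no. 1293.

\bibitem[JNT]{JNT} B. Jaye, F. Nazarov, and X. Tolsa. {\em The measures with an associated square function operator bounded in $L^2$.} Adv. Math. 339 (2018), 60--112.

\bibitem[MPV]{MPV} J. Mateu, L. Prat, and J. Verdera. {\em The capacity associated to signed Riesz kernels, and Wolff potentials.} J. Reine Angew. Math. 578 (2005), 201--223.

\bibitem[MP]{MP} P. Mattila and D. Preiss. {\em Rectifiable measures in $\R^n$ and existence of principal values for singular integrals.} J. London Math. Soc. 52 (1995), 482--496.

\bibitem[Me]{Me} M.S. Melnikov. {\em Analytic capacity: discrete approach and curvature of a measure.} Sb. Math. 186 (1995), 827--846.

\bibitem[MV]{MV} M.S. Melnikov and J. Verdera. {\em A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs.} Internat. Math. Res. Notices (1995), 325--331.

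\bibitem[NV]{NV} A. Naber and D. Valtorta. {\em Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps.} Ann. of Math. 185 (2017), 131--227.

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa, and A. Volberg. {\em On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1.} Acta Math. 213 (2014), 237--321.

\bibitem[OA]{OA} OpenAI. {\em Riesz transforms and uniform rectifiability in higher codimension.} Preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem[Pr]{Pr} L. Prat. {\em On the semiadditivity of the capacities associated with signed vector valued Riesz kernels.} Trans. Amer. Math. Soc. 364 (2012), 5673--5691.

\bibitem[Ri]{Ri} M. Riesz. {\em L'int\'egrale de Riemann--Liouville et le probl\`eme de Cauchy.} Acta Math. 81 (1949), 1--223.

\bibitem[To]{To} X. Tolsa. {\em New criteria for the rectifiability of Radon measures in terms of Riesz transforms.} arXiv:2512.14534.

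\bibitem[Vo]{Vo} A. Volberg. {\em Calder\'on--Zygmund capacities and operators on nonhomogeneous spaces.} CBMS Regional Conf. Ser. in Math. 100, Amer. Math. Soc., Providence, 2003.

\end{thebibliography}

\end{document}
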